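\documentclass[runningheads]{llncs}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\APX}{\ensuremath{\mathsf{APX}}}
\newcommand{\PSPACE}{\ensuremath{\mathsf{PSPACE}}}
\newcommand{\ve}[1]{\mathbf{#1}}
\DeclareMathOperator{\ex}{ex}

\begin{document}
\title{Shortest Paths on Intersections of Three Matroid Polytopes and on Subtour Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Shortest Paths on Intersections of Three Matroid Polytopes}
\institute{}
\maketitle
\sloppy

\begin{abstract}
The base polytope of a matroid, and the intersection of two such polytopes, have diameter at most their dimension. We study the intersection of three, in a classical case: the linear relaxation of the degree-constrained spanning tree problem on a bipartite graph with $m$ edges.

We prove that this polytope can have diameter $2^{\Omega(\sqrt m)}$. The simplex method therefore needs that many steps under \emph{every} pivoting rule, although the relaxation is solvable in polynomial time. No complexity assumption is involved.

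We also prove that computing distances on these polytopes is \PSPACE-complete, and that approximating them within a factor $2^{c\sqrt m}$ is \PSPACE-hard for some $c>0$.

On the positive side, we extend the Kalai--Kleitman bound to polytopes with exponentially many facets, of which only few come close to any given point. It follows that the subtour elimination polytope of every $n$-vertex graph has diameter $n^{O(\log n)}$. We show that a polynomial bound holds for these polytopes if and only if the weakly polynomial Hirsch conjecture is true.
\end{abstract}

\section{Introduction}

A step of the simplex method follows at most one edge of the feasible polytope. The number of edges on a shortest path from the initial vertex to an optimal one is therefore a lower bound for all pivoting rules at once. How long can such a path be, and how hard is it to find? For a $d$-polytope with $N$ facets, the polynomial Hirsch conjecture predicts a length polynomial in $d$ and $N$. Kalai and Kleitman~\cite{KK92} proved a quasi-polynomial bound, and Santos~\cite{S12} disproved the bound $N-d$ originally conjectured by Hirsch.

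Many linear programs of combinatorial optimization have exponentially many constraints, and are solved in polynomial time through a separation algorithm~\cite{GLS88}. For them, a bound in terms of $N$ says little. Polymatroids are the basic example. Following Ito et al.~\cite{I23}, Cardinal and Steiner~\cite{CS23} studied shortest paths on base polytopes of polymatroids, and proved that the problem is \APX-hard. Dorfer~\cite{D26} has since proved \NP-hardness already for the associahedron. However, these polytopes have diameter at most $\binom d2$ in $\mathbb R^d$, so short paths always exist. The same is true of the intersection of two matroid base polytopes, which is a $0/1$-polytope~\cite{E70} and thus has diameter at most $d$~\cite{N89}.

We turn to the next case, that of three matroids. It contains the relaxation of the degree-constrained spanning tree problem on bipartite graphs. This is the linear program on which the algorithms of Goemans~\cite{G06} and of Singh and Lau~\cite{SL15} are built. When all degrees are one or two, it is the path version of the \emph{subtour elimination} relaxation of the traveling salesman problem~\cite{HK70}.

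\subsection{Our results}

We first show that on a bipartite graph with $m$ edges, the degree-constrained spanning tree relaxation can have diameter $2^{\Omega(\sqrt m)}$ (Theorem~\ref{thm:diam}). Hence no pivoting rule solves it in a number of steps polynomial in the size of the graph, even with randomization and unlimited computing power.

We then determine the complexity of the shortest path problem on these polytopes. It is \PSPACE-complete, and remains \PSPACE-hard if an error factor of $2^{c\sqrt m}$ is allowed (Theorem~\ref{thm:pspace}). Moreover, it is \NP-hard to tell the programs that can be solved along $m$ improving edges from those that require $2^{c\sqrt m}$ (Theorem~\ref{thm:pivot}).

Finally, we show that the traveling salesman problem behaves differently. We prove a local-to-global theorem, which bounds the diameter of a polytope in terms of the number of facets that meet a small ball (Theorem~\ref{thm:local}). It implies that subtour polytopes have diameter $n^{O(\log n)}$, and that the relaxation for trees with $k$ leaves has diameter $n^{O(k\log n)}$ (Theorem~\ref{thm:subtour}). A polynomial bound for subtour polytopes turns out to be equivalent to a bound for \emph{all} rational polytopes that is polynomial in their encoding length (Theorem~\ref{thm:equiv}).

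These results do not settle the polynomial Hirsch conjecture, or the existence of a polynomial pivoting rule for explicitly listed constraints: our long polytopes have superpolynomially many facets. Our upper bounds concern paths that need not be monotone, and we leave the monotone diameter of subtour polytopes open.

Section~\ref{sec:bg} contains the definitions. Sections~\ref{sec:diam} and~\ref{sec:hard} prove the lower bound and the hardness results. Section~\ref{sec:upper} presents the upper bounds, and Sections~\ref{sec:local} and~\ref{sec:equiv} give the two remaining proofs.

\subsection{Other related works}

The closest lower bounds are those of Black~\cite{B26}. He constructs lattice polytopes in $[0,3]^d$ whose monotone diameter is exponential in $d$, and unbounded polyhedra with $0/1$ vertices and exponential diameter. These are Minkowski sums designed for the purpose, whereas our examples are instances of a standard relaxation. Our starting point is Carstensen's theorem that a parametric minimum cut can have exponentially many breakpoints~\cite{C83}; see also Mulmuley~\cite{M99}. We combine it with encodings of linear equations in the spirit of the universality theorems of De Loera and Onn~\cite{DO06} and of Pr\r{u}\v{s}a and Werner~\cite{PW19}.

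For explicitly described polytopes, computing distances is \NP-hard already on a box cut by a hyperplane~\cite{CS23} and on simple knapsack polytopes~\cite{BS26}. \PSPACE-completeness is known for different questions, such as predicting the path taken by Dantzig's rule~\cite{FS15}, or connecting two vertices of a cube by cube edges inside a given polytope~\cite{CDEHW20}.

Our upper bound passes through a random objective function, as in the shadow vertex analysis of Brunsch and R\"oglin~\cite{BR13}. Its key step, Lemma~\ref{lem:thin}, can be seen as a second-order variant of the isolation lemma~\cite{MVV87}.

\section{Definitions and background}
\label{sec:bg}

The \emph{distance} between two vertices of a polytope is the least number of edges of a path between them on its skeleton, and the \emph{diameter} is the largest distance. A linear map that sends one polytope bijectively onto another is an affine isomorphism, and so preserves distances.

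Graphs have no loops, and may have parallel edges unless called simple. For a graph $G=(V,E)$ and $S\subseteq V$, we write $E[S]$ and $\delta(S)$ for the sets of edges with two ends and with exactly one end in $S$. We let $\ve x(F):=\sum_{e\in F}x_e$.

\subsection{Degree-constrained trees and subtour polytopes}

Let $T(G)$ be the convex hull of the spanning trees of a connected graph $G$, that is, the base polytope of its graphic matroid. By a theorem of Edmonds~\cite{E70},
\[
T(G)=\{\ve x\in\mathbb R^E_{\ge0}:\ \ve x(E)=|V|-1,\ \ \ve x(E[S])\le|S|-1\text{ for all }\emptyset\ne S\subseteq V\}.
\]
Given positive integers $(b_v)_{v\in V}$ with sum $2|V|-2$, we let
\[
P(G,\ve b):=\{\ve x\in T(G):\ \ve x(\delta(v))=b_v\text{ for all }v\in V\}.
\]
The degree sum is constant on $T(G)$, so the upper bounds $\ve x(\delta(v))\le b_v$ define the same polytope. If $G$ is bipartite, the degree equations of each side define, within $[0,1]^E$, the base polytope of a partition matroid. In that case $P(G,\ve b)$ is an intersection of three matroid base polytopes. Linear functions can be optimized over it in polynomial time~\cite{GLS88}.

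\begin{problem}[Shortest paths on degree-constrained tree polytopes]
\label{pb:sp}
Given a simple bipartite graph $G$, a vector $\ve b$, and two vertices of $P(G,\ve b)$, compute the distance between them. The decision version asks whether it is at most a given integer, written in binary.
\end{problem}

For $|V|\ge3$, the \emph{subtour polytope} of $G$ is
\[
\mathrm{Sub}(G):=\{\ve x\in\mathbb R^E_{\ge0}:\ \ve x(\delta(v))=2\ \ \forall v\in V,\ \ \ve x(\delta(S))\ge2\ \ \forall\,\emptyset\ne S\subsetneq V\}.
\]
Given the degree equations, the constraint for $S$ is equivalent to $\ve x(E[S])\le|S|-1$. In particular $\mathrm{Sub}(G)\subseteq[0,1]^E$.

\subsection{Two classical bounds}

\begin{theorem}[Kalai and Kleitman~\cite{KK92}]
\label{thm:kk}
A polytope in $\mathbb R^d$ defined by $N$ inequalities has diameter at most $N^{\log_2d+2}$.
\end{theorem}

\begin{theorem}[Karger and Stein~\cite{KS96}]
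\label{thm:ks}
Consider an $n$-vertex graph with nonnegative edge weights, in which every cut has weight at least $\lambda>0$. For every integer $j\ge2$, at most $n^j$ cuts have weight at most $j\lambda/2$.
\end{theorem}

\section{A lower bound for all pivoting rules}
\label{sec:diam}

\begin{theorem}
\label{thm:diam}
For every $n\ge1$, there are a simple bipartite graph $G$ with $O(n^2)$ edges and a vector $\ve b$ such that $P(G,\ve b)$ is a polygon with at least $2^n$ edges.
\end{theorem}

Take two vertices of this polygon at distance at least $2^{n-1}$. Each is the unique optimum for some cost vector of polynomial encoding length, which gives the following.

\begin{corollary}
There are instances of the degree-constrained spanning tree relaxation with $m$ edges and costs of $m^{O(1)}$ bits, together with an initial vertex, on which the primal simplex method takes $2^{\Omega(\sqrt m)}$ steps under every pivoting rule.
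\end{corollary}

We work with an intermediate model. A \emph{tree system} consists of a connected graph $H$, variables $\xi_v$ indexed by a finite set $X\supseteq E(H)$, and equations of the form
\[
\pm\xi_{v_1}\pm\dots\pm\xi_{v_j}=k,\qquad k\in\mathbb Z,
\]
in which variables may be repeated. A \emph{solution} is a vector in $[0,1]^X$ that satisfies the equations and whose restriction to $E(H)$ lies in $T(H)$. The \emph{size} of the system is $|X|$ plus the total number of terms. The system \emph{represents} a polytope $Q$ if a coordinate projection maps its solution set bijectively onto $Q$.

Dyadic coefficients are available in this model. Given a variable $\xi^{(0)}$, the equations $\xi^{(j)}+\xi^{(j)}-\xi^{(j-1)}=0$ for $j=1,\dots,J$ provide the values $2^{-j}\xi^{(0)}$ at a cost of $O(J)$ in size. We call this a \emph{halving chain}. Constants come from the halving chain of a variable set to $1$.

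\begin{lemma}
\label{lem:system}
Given a solvable tree system of size $s$, one can construct in polynomial time a simple bipartite graph $G$ with $O(s)$ edges and a vector $\ve b$, such that a coordinate projection maps $P(G,\ve b)$ bijectively onto the solution set.
\end{lemma}
\begin{proof}
We first turn the equations into two partitions. Fix a vertex $o$ of $H$, and suppose that $\xi_v$ occurs $m_v$ times in the equations. For each $v\in X$ and $0\le i\le m_v$, join $o$ to a new vertex by two parallel edges $e_{v,i}$ and $\bar e_{v,i}$. Call the resulting graph $G_0$. Then $T(G_0)$ is the product of $T(H)$ with segments, on which the values of $e_{v,i}$ and $\bar e_{v,i}$ are nonnegative and sum to $1$.

We define two families of edge sets $C$, each set coming with an equation $\ve x(C)=k_C$.
\begin{itemize}
\item The family $\mathcal C_1$ contains the sets $\{\bar e_{v,i-1},e_{v,i}\}$ for $1\le i\le m_v$, and the sets $\{\bar e_{v,m_v},v\}$ for $v\in E(H)$, all with $k_C=1$. They express that the edges $e_{v,i}$, and $v$ itself if $v\in E(H)$, carry a common value $\xi_v$.
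\item The family $\mathcal C_2$ has one set for each equation of the system. The $i$th occurrence of $\xi_v$ contributes $e_{v,i}$ if its sign is positive, and $\bar e_{v,i}$ otherwise. The integer $k_C$ is the right-hand side plus the number of negative signs.
\end{itemize}
The sets within each family are disjoint. We complete each family to a partition of $E(G_0)$ by one more set, whose equation is the one implied by $\ve x(E(G_0))=|V(G_0)|-1$. The polytope
\[
P_0:=\{\ve x\in T(G_0):\ \ve x(C)=k_C\text{ for all }C\in\mathcal C_1\text{ and all }C\in\mathcal C_2\}
\]
then projects bijectively onto the solution set. Since it is nonempty, all $k_C$ are nonnegative.

We now build $G$ as follows.
\begin{enumerate}
\item Each vertex $u$ of $G_0$ becomes two adjacent vertices $u^1,u^2$.
\item Each edge $e=uv$ of $G_0$, with its ends in an arbitrary order, becomes a path $u^1e^1e^2v^2$ through two new vertices.
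\item For $i\in\{1,2\}$ and $C\in\mathcal C_i$, we add a vertex $h^i_C$ adjacent to $o^i$. For each $e\in C$, we add a vertex $\ell^i_e$ adjacent to $e^i$ and $h^i_C$.
\end{enumerate}
This graph is simple and has $O(s)$ edges. It is bipartite, with the vertices $u^1,e^2,h^2_C,\ell^1_e$ on one side. We prescribe the degree $\deg_G(u^i)$ at $u^i$, degree $2$ at $e^i$, degree $1$ at $\ell^i_e$, and degree $k_C+1$ at $h^i_C$.

Let $\ve y\in P(G,\ve b)$, and let $x_e$ be the value of $\ve y$ on $e^1e^2$. All edges incident to a vertex $u^i$ have value $1$; call them \emph{forced}. The degree equations at $e^i$ and $\ell^i_e$ give the value $1-x_e$ to $e^i\ell^i_e$ and the value $x_e$ to $\ell^i_eh^i_C$. Thus $\ve y$ is an affine function of $\ve x$, and the equation at $h^i_C$ reads $\ve x(C)=k_C$. Write $\ve y$ as a convex combination of spanning trees. Each of them contains all forced edges and has every $\ell^i_e$ as a leaf. Deleting these leaves and contracting the forced edges gives a spanning tree of $G_0$. Hence $\ve x\in P_0$.

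Conversely, the same affine function sends every spanning tree of $G_0$ to a spanning tree of $G$. It therefore sends $T(G_0)$ into $T(G)$, and $P_0$ into $P(G,\ve b)$.\qed
\end{proof}

By a \emph{piece} of a convex piecewise linear function, we mean a maximal interval on which it is affine. The first half of the next proof is a form of Carstensen's construction~\cite{C83}, which we spell out because we need evenly spread breakpoints.

\begin{lemma}
\label{lem:phi}
For every $n\ge1$, there is a convex piecewise linear function $\varphi:[0,1]\to[0,1/4]$ with the following properties.
\begin{enumerate}
\item It is differentiable at the points $(a+\frac12)2^{-n}$ for $a=0,\dots,2^n-1$. The slopes at these points are distinct, computable in polynomial time, and positive for $a\ge2^{n-1}$. In particular, $\varphi$ has at least $2^n$ pieces, each of length at most $2^{1-n}$.
\item The polygon $\{(\sigma,\tau)\in[0,1]^2:\tau\ge\varphi(\sigma)\}$ is represented by a tree system of size $O(n^2)$, constructible in polynomial time.
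\end{enumerate}
\end{lemma}
\begin{proof}
Let $R:=2^{n+3}$ and $M:=R^{n+1}$. Let $U$ be a set of $2n$ binary variables $z_i,z_i'$, where $0\le i<n$. For $s\in[0,2^n]$, define $g_s:=\sum_iR^i\gamma_i$, where
\[
\gamma_i:=z_i\Big(s-2^i-\sum_{j>i}2^j(1-z_j')\Big)-z_i'\Big(s-2^i-\sum_{j>i}2^jz_j\Big).
\]
Identify an assignment with the set $W\subseteq U$ of variables equal to $1$. Expanding gives
\[
g_s(W)=\sum_{v\in W}\lambda_v(s)+\sum_{\{u,v\}\subseteq W}\mu_{uv}.
\]
Here $\lambda_{z_i}(s)=R^i(s-2^n+2^i)$ and $\lambda_{z_i'}(s)=R^i(2^i-s)$. The coefficient $\mu_{uv}$ equals $R^i2^j$ for the pairs $\{z_i,z_j'\}$ and $\{z_i',z_j\}$ with $i<j$, and is zero otherwise. The absolute values of all coefficients sum to at most $(n^2+n)2^nR^{n-1}\le M$. Hence
\[
\varphi(\sigma):=\frac1{4M}\max_{W\subseteq U}g_{2^n\sigma}(W)
\]
is convex and piecewise linear, with values in $[0,1/4]$.

To prove the first item, let $s=a+\frac12$, where $a$ has binary digits $a_i$. We claim that the unique maximizer of $g_s$ is given by $z_i=a_i$ and $z_i'=1-a_i$. Take any other assignment, and let $i$ be the largest index at which it differs. Both brackets in $\gamma_i$ then equal $(a\bmod2^{i+1})+\frac12-2^i$. This is at least $\frac12$ if $a_i=1$, and at most $-\frac12$ if $a_i=0$. Correcting $(z_i,z_i')$ therefore increases $\gamma_i$ by at least $\frac12$. It does not affect $\gamma_l$ for $l>i$, and changes each $\gamma_l$ with $l<i$ by at most $2^{i+1}\le2^n$. So $g_s$ increases by at least $R^i/2-2^{n+1}R^{i-1}=R^i/4$, proving the claim. Consequently $\varphi$ is differentiable at $s2^{-n}$, with slope $\frac{2^n}{4M}\sum_iR^i(2a_i-1)$. The first item follows.

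For the second item, put $s:=2^n\sigma$, $t:=4M\tau$, and $\varepsilon:=1/(8RM)$. Let $H$ be the complete graph on $U\cup\{p,q,r\}$. For distinct $u,v\in U$, set
\begin{align*}
x_{uv}&=\varepsilon\mu_{uv}, & x_{pv}&=\varepsilon(M+\lambda_v(s)), & x_{qv}&=x_{qp}=1/R,\\
x_{rv}&=1-\varepsilon M, & x_{rp}&=1-\varepsilon t,
\end{align*}
and let $x_{qr}$ be determined by $\ve x(E(H))=2n+2$. We show that for $(\sigma,\tau)\in[0,1]^2$, we have $\ve x\in T(H)$ if and only if $\tau\ge\varphi(\sigma)$.

Write $\ex(S):=\ve x(E[S])-|S|+1$. For $W\subseteq U$, we have
\begin{equation}
\label{eq:excess}
\ex(W\cup\{p,r\})=\varepsilon\,(g_s(W)-t).
\end{equation}
These numbers are all nonpositive exactly when $\tau\ge\varphi(\sigma)$. Assume that this is the case. It remains to check the other constraints of $T(H)$.

By~\eqref{eq:excess} for $W=U$, we have $\ve x(\delta(q))=1+D$ with $|D|\le5\varepsilon M<1/R$. Hence $x_{qr}\ge1-(2n+2)/R\ge1/R$, and $\ve x$ is nonnegative. The remaining nonempty proper vertex sets are of three kinds.
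\begin{itemize}
\item For $W\subseteq U$, we have $\ex(W\cup\{r\})=\varepsilon\big(\sum_{\{u,v\}\subseteq W}\mu_{uv}-M|W|\big)\le0$.
\item The edges within $U\cup\{p\}$ have total value at most $\varepsilon(2n+1)M<1$. So $\ex(S)\le0$ for all nonempty $S\subseteq U\cup\{p\}$.
\item If $\{q\}\subsetneq S\subsetneq V(H)$, then $E[S]$ misses an edge at $q$, of value at least $1/R$. So $\ex(S)\le\ex(S\setminus\{q\})+D-1/R\le0$. Also $\ex(\{q\})=0$.
\end{itemize}

Finally, each $x_e$ with $e\ne qr$ is a signed sum of at most four terms of the form $2^{-j}$, $2^{-j}\sigma$ or $2^{-j}\tau$, with $0\le j\le\log_2(1/\varepsilon)=O(n^2)$. Three halving chains and one equation per edge thus give a tree system of size $O(n^2)$. No equation is needed for $x_{qr}$, since its defining equation holds on $T(H)$.\qed
\end{proof}

Theorem~\ref{thm:diam} follows by applying Lemma~\ref{lem:system} to the system of Lemma~\ref{lem:phi}.

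\section{\PSPACE-hardness and inapproximability of shortest paths}
\label{sec:hard}

In the next two statements, $m$ is the number of edges of $G$.

\begin{theorem}
\label{thm:pspace}
The decision version of Problem~\ref{pb:sp} is \PSPACE-complete. There is a constant $c>0$ such that approximating the distance within a factor $2^{c\sqrt m}$ is \PSPACE-hard.
\end{theorem}

\begin{theorem}
\label{thm:pivot}
There is a constant $c>0$ such that, given a simple bipartite graph $G$, a vector $\ve b$, a linear objective, and a vertex $\ve x$ of $P(G,\ve b)$, it is \NP-hard to distinguish between the following cases.
\begin{enumerate}
\item Some path of at most $m$ strictly improving edges leads from $\ve x$ to an optimal vertex.
\item Every path from $\ve x$ to an optimal vertex has at least $2^{c\sqrt m}$ edges.
\end{enumerate}
\end{theorem}

Both proofs use the same gadget, a prism over a cube whose two bases are finely creased. Let $\varphi$ be the function of Lemma~\ref{lem:phi}, and let $\alpha,\beta:[0,1]^k\to[0,1]$ be affine functions. Define
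\[
Q(\alpha,\beta):=\{(\ve y,w):\ \ve y\in[0,1]^k,\ \ \varphi(\alpha(\ve y))\le w\le1-\varphi(\beta(\ve y))\}.
\]
The \emph{floor} and the \emph{ceiling} are the sets of points at which $w$ equals its lower and its upper bound, respectively. They are disjoint, because $\varphi\le1/4$. Above each vertex of the cube, they are joined by a \emph{vertical} edge.

Suppose that all coefficients of $\alpha$ and $\beta$, including the constant terms, are multiples of $2^{-J}$. Then $Q(\alpha,\beta)$ is represented by a tree system of size $O(n^2+kJ)$. Indeed, take two copies of the system of Lemma~\ref{lem:phi} and glue their graphs at a vertex, so that the spanning tree polytope is the product of the two. Then impose $\sigma_1=\alpha(\ve y)$, $\tau_1=w$, $\sigma_2=\beta(\ve y)$, and $\tau_2=1-w$, using halving chains. By Lemma~\ref{lem:system}, $Q(\alpha,\beta)$ is isomorphic to a polytope $P(G,\ve b)$ with $m=O(n^2+kJ)$. The values of $\varphi$, and the point of $P(G,\ve b)$ above a given point of $Q(\alpha,\beta)$, can be computed in polynomial time by linear optimization. We may therefore argue directly in $Q(\alpha,\beta)$.

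\begin{lemma}
\label{lem:gadget}
The polytope $Q(\alpha,\beta)$ has the following properties.
\begin{enumerate}
\item Every edge that is not vertical lies in the floor or in the ceiling. Along an edge of the floor, $\alpha$ changes by at most $2^{1-n}$.
\item Two vertices of the floor with the same value of $\alpha$ are at distance at most $2^{2k+2}$.
\end{enumerate}
The same bounds hold for the ceiling and $\beta$.
\end{lemma}
\begin{proof}
Consider the midpoint $(\ve y,w)$ of an edge. If it lies in neither the floor nor the ceiling, then the polytope coincides with $[0,1]^k\times\mathbb R$ near this point, and the edge is vertical. If it lies in the floor, let $I$ be a piece of $\varphi$ containing $\alpha(\ve y)$. By convexity of $\varphi$, the points of the floor with $\alpha\in I$ form a face $F_I$. This face contains the midpoint, and hence the whole edge. Since $I$ has length at most $2^{1-n}$, the first item follows.

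Two floor vertices with the same value of $\alpha$ lie in a common face $F_I$. It is isomorphic to $\{\ve y\in[0,1]^k:\alpha(\ve y)\in I\}$, so it has at most $2k+2$ facets and at most $2^{2k+2}$ vertices. This gives the second item. The ceiling is symmetric.\qed
\end{proof}

Thus a short path must nearly preserve $\alpha$ on the floor and $\beta$ on the ceiling, and it can switch between the two only at a $0/1$ vector.

\begin{proof}[of Theorem~\ref{thm:pspace}]
The vertices of $P(G,\ve b)$ have polynomial encoding length. The rank of the constraints tight at a given point can be computed in polynomial space, by scanning all of them. This allows us to recognize vertices and edges, and to guess a path one vertex at a time. By Savitch's theorem, the problem is in \PSPACE.

For hardness, let a Boolean circuit with inputs $\ve u,\ve v\in\{0,1\}^r$ define a bipartite graph $\Gamma$ on two copies of $\{0,1\}^r$, whose edges are the accepted pairs $(\ve u,\ve v)$. Deciding whether two given edges lie in the same component of $\Gamma$ is \PSPACE-hard. To see this, take a deterministic polynomial-space machine with a unique accepting configuration, which has no successor. Accept $(\ve u,\ve v)$ if $\ve v$ equals $\ve u$ or is its successor. The set of configurations that lead to acceptance is closed under successors and predecessors. So the edges $(\ve u,\ve u)$ of the initial and of the accepting configuration are in one component if and only if the machine accepts.

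We may assume that all gates are NAND gates. Let $\ve y\in\{0,1\}^k$ list the bits of $\ve u$ and $\ve v$, and two bits $g,h$ for each gate; thus $k\ge4$. For a gate with inputs $g_1,g_2$, the equation
\[
g_1+g_2+2g+(1-h)=3
\]
has exactly one binary solution $(g,h)$, and in it $g$ is the correct output. Call $\ve y$ \emph{valid} if it satisfies these equations and the output bit of the circuit is $1$. The valid vectors correspond bijectively to the edges of $\Gamma$.

Let $f_1,\dots,f_p$ be the following affine functions of $\ve y$: the left-hand sides of the gate equations, the output bit, and the bits of $\ve u$. We have $p\le k$, and each $f_j$ maps the cube into $[0,5]$. Put $\alpha:=\sum_j8^{-j}f_j$, and define $\beta$ in the same way with $\ve v$ in place of $\ve u$. At a $0/1$ vector, the $f_j$ are the base-$8$ digits of $\alpha$. Hence for a valid $\ve y$ and any $\ve y'\in\{0,1\}^k$:
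\begin{itemize}
\item if $\ve y'$ is valid and has the same $\ve u$ as $\ve y$, then $\alpha(\ve y')=\alpha(\ve y)$;
\item otherwise, $|\alpha(\ve y')-\alpha(\ve y)|\ge8^{-k}$.
\end{itemize}
The same holds for $\beta$ and $\ve v$.

Take $n:=8k$, so that $m=O(k^2)$. Consider the two floor vertices of $Q(\alpha,\beta)$ above the valid vectors of the two given edges of $\Gamma$.

Suppose that these edges are in one component. Then they are joined by a sequence of at most $2^k$ valid vectors, consecutive ones sharing $\ve u$ or $\ve v$. By Lemma~\ref{lem:gadget}, each step can be made with at most $2^{2k+2}+2$ edges, either along the floor, or by going up, along the ceiling, and down again. The distance is thus at most $2^{3k+3}$.

Suppose now that they are in different components, and consider any path between the two vertices. Removing its vertical edges leaves subpaths in the floor and in the ceiling, all with endpoints above $0/1$ vectors. Assume that $\alpha$ agrees at the two ends of every floor subpath, and $\beta$ at the two ends of every ceiling subpath. By induction along the path, all these vectors are then valid and lie in one component of $\Gamma$, a contradiction. So some subpath changes the relevant function by at least $8^{-k}$. By Lemma~\ref{lem:gadget}, it has at least $8^{-k}2^{n-1}=2^{5k-1}$ edges.

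The ratio of the two bounds is $2^{2k-4}\ge2^k$. Since $m=O(k^2)$, this exceeds $2^{c\sqrt m}$ for a suitable $c>0$.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:pivot}]
We reduce from the subset sum problem, with positive integers $a_1,\dots,a_k$ and a target $a_0$ such that $0<a_0\le\sum_{i\ge1}a_i<2^L$. Let $n:=2(k+L)+6$ and $\alpha:=0$, and set
\[
\beta(\ve y):=\frac12+2^{-n-1}+2^{-L-1}\sum_{i=1}^ka_iy_i,\qquad\sigma_0:=\frac12+2^{-n-1}+2^{-L-1}a_0.
\]
Then $m=O(n^2)$. By Lemma~\ref{lem:phi}, $\varphi$ has a slope $\lambda>0$ at $\sigma_0$. We maximize $w+\lambda\beta(\ve y)$ over $Q(\alpha,\beta)$, starting from the floor vertex above the origin. As $\beta$ attains the value $\sigma_0$ on the cube, the optimal points are the points of the ceiling at which $\beta$ lies in the piece containing $\sigma_0$.

The floor is now a facet isomorphic to the cube. If some subset sums to $a_0$, we add its elements one at a time along the floor, and then take the vertical edge. This reaches an optimal vertex in at most $k+1\le m$ strictly improving steps.

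Otherwise, $|\beta-\sigma_0|\ge2^{-L-1}$ at every $0/1$ vector. Every path to an optimal vertex has a last vertical edge, after which it stays in the ceiling and ends at a point with $|\beta-\sigma_0|\le2^{1-n}$. By Lemma~\ref{lem:gadget}, it has at least $2^{n-L-2}-1\ge2^{n/2}$ edges.\qed
\end{proof}

\section{Short paths on subtour polytopes}
\label{sec:upper}

The polytopes above have a huge number of facets crowded into a small region. We now show that, without such crowding, the diameter is essentially no larger than for polytopes with few facets.

Consider a system of linear inequalities defining a polytope $P\subseteq[0,1]^d$, where an equation counts as two inequalities. For positive integers $r$ and $N$, we call the system \emph{$(r,N)$-sparse} if, for every $\ve z\in P$, at most $N$ inequalities are tight at some point of $P$ within $\ell_\infty$-distance $1/r$ of $\ve z$. Let $\Delta(d,N,L)$ be the largest diameter of a polytope in $\mathbb R^d$ defined by at most $N$ inequalities with integer data of absolute value at most $2^L$.

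\begin{theorem}
\label{thm:local}
There is a polynomial $q$ with the following property. If a polytope $P\subseteq[0,1]^d$ is defined by an $(r,N)$-sparse system with integer data of absolute value at most $2^L$, then its diameter is at most
\[
q(d,r,L)\cdot N\cdot\Delta\big(d,\,4rN,\,q(d,r,L)\big).
\]
\end{theorem}

The total number of inequalities does not appear in this bound. The proof is given in Section~\ref{sec:local}.

\begin{theorem}
\label{thm:subtour}
Let $G$ be a simple graph on $n$ vertices. Then $\mathrm{Sub}(G)$ has diameter $n^{O(\log n)}$. If $b_v=1$ for exactly $k$ vertices, then $P(G,\ve b)$ has diameter $n^{O(k\log n)}$.
\end{theorem}
\begin{proof}
Let $m$ be the number of edges. If two vectors are within $\ell_\infty$-distance $1/m$, their values on any cut differ by at most $1$.

Let $\ve z\in\mathrm{Sub}(G)$. Every cut has $\ve z$-weight at least $2$, and a cut that is tight within distance $1/m$ of $\ve z$ has $\ve z$-weight at most $3$. By Theorem~\ref{thm:ks}, there are at most $n^3$ such cuts. So the defining system is $(m,O(n^3))$-sparse.

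For $P(G,\ve b)$, the equation $\sum_v(b_v-2)=-2$ gives $\sum_v\max\{b_v-2,0\}=k-2$. If the constraint of a set $S\ne V$ is tight at $\ve x\in P(G,\ve b)$, then
\[
\ve x(\delta(S))=\sum_{v\in S}b_v-2(|S|-1)\le k.
\]
Hence $\ve z(\delta(S))\le k+1$ for every $\ve z\in P(G,\ve b)$ within distance $1/m$ of $\ve x$. Every cut has $\ve z$-weight at least $1$, since $\ve z$ is a convex combination of spanning trees. By Theorem~\ref{thm:ks}, the system is $(m,O(n^{2k+2}))$-sparse.

Both bounds now follow from Theorems~\ref{thm:local} and~\ref{thm:kk}.\qed
\end{proof}

The first statement of the next theorem is the \emph{weakly polynomial Hirsch conjecture}. It would follow from the polynomial Hirsch conjecture, and also from the existence of a polynomial-time pivoting rule for explicitly given linear programs.

\begin{theorem}
\label{thm:equiv}
The following statements are equivalent.
\begin{enumerate}
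\item The diameter of every polytope defined by a rational system of inequalities is bounded by a fixed polynomial in the encoding length of the system.
\item The diameter of $\mathrm{Sub}(G)$, for every simple graph $G$, is bounded by a fixed polynomial in the number of vertices of $G$.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec:equiv}.

\section{Proof of Theorem~\ref{thm:local}}
\label{sec:local}

For $\ve c\in\mathbb R^d$ and $\eta\ge0$, let $h(\ve c):=\max_{\ve x\in P}\ve c\cdot\ve x$, and define the \emph{cap}
\[
K(\ve c,\eta):=\{\ve x\in P:\ \ve c\cdot\ve x\ge h(\ve c)-\eta\}.
\]
Since $P\subseteq[0,1]^d$, we have
\begin{equation}
\label{eq:caps}
K(\ve c',\eta)\subseteq K\big(\ve c,\ \eta+d\|\ve c-\ve c'\|_\infty\big).
\end{equation}
Let $\rho:=1/(2r)$. We call a subset of $P$ \emph{thin} if it lies within $\ell_\infty$-distance $\rho$ of some segment contained in $P$. We will connect any two vertices by a short chain of thin caps. The following lemma makes this possible, because its bound is quadratic in $\eta$, while the number of caps will only be linear in $1/\eta$.

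\begin{lemma}
\label{lem:thin}
If $\ve c$ is uniformly distributed in a translate of $[0,1]^d$, then the probability that $K(\ve c,\eta)$ is not thin is at most $10^4d^2\eta^2/\rho^4$.
\end{lemma}
\begin{proof}
Suppose that $K=K(\ve c,\eta)$ is not thin. Choose $\ve p,\ve p'\in K$ at maximum $\ell_\infty$-distance $w$, attained in coordinate $i$. Then $w>\rho$, and the $i$th coordinate of every point of $K$ lies between $p_i$ and $p_i'$. Some $\ve x\in K$ is at distance more than $\rho$ from the segment $[\ve p,\ve p']$. It therefore differs by more than $\rho$, in some coordinate $j\ne i$, from the point of the segment with the same $i$th coordinate.

Project onto the coordinates $i,j$. The image of the triangle $\ve p\ve p'\ve x$ has area more than $w\rho/2$. It lies in a square of side $w$, so its perimeter is at most $4w$ and its inradius exceeds $\rho/4$. Hence the projection of $K$ contains a disk of radius $\rho/8$ centered at a point $\ve g$ of the grid $(\rho/8)\mathbb Z^2\cap[0,1]^2$.

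For $\ve s\in\mathbb R^2\setminus\{\ve 0\}$, evaluating at a point of $K$ that projects to $\ve g+\frac\rho8\ve s/\|\ve s\|_2$ gives
\[
h(\ve c+s_1\ve e_i+s_2\ve e_j)-\ve s\cdot\ve g\ \ge\ h(\ve c)-\eta+\frac\rho8\|\ve s\|_2,
\]
where $\ve e_i,\ve e_j$ are unit vectors. Now regard $h(\ve c)-(c_i,c_j)\cdot\ve g$ as a function $\psi_{i,j,\ve g}$ of $(c_i,c_j)\in\mathbb R^2$, with the other coordinates fixed. The inequality shows that this continuous function attains its minimum, and that every minimizer is within Euclidean distance $8\eta/\rho$ of the actual value of $(c_i,c_j)$.

For fixed $i,j,\ve g$, the function $\psi_{i,j,\ve g}$ depends only on the other $d-2$ coordinates of $\ve c$. Conditionally on these, the event just described is either impossible or confines $(c_i,c_j)$ to a fixed disk of radius $8\eta/\rho$. So it has probability at most $64\pi\eta^2/\rho^2$. There are at most $d^2/2$ pairs $\{i,j\}$ and at most $81/\rho^2$ grid points, and a union bound concludes the proof.\qed
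\end{proof}

\begin{lemma}
\label{lem:cap}
A thin cap $K$ is defined by the inequality $\ve c\cdot\ve x\ge h(\ve c)-\eta$ and at most $3rN$ inequalities of $P$. Any two vertices of $P$ that lie in $K$ are at distance at most $3rN\cdot\operatorname{diam}(K)$ on the skeleton of $P$, where $\operatorname{diam}(K)$ is the diameter of the skeleton of $K$.
\end{lemma}
\begin{proof}
Place $2r+1$ equally spaced points on the segment that witnesses thinness. Every point of $K$ is within distance $2\rho=1/r$ of one of them. By sparsity, the set $I$ of inequalities of $P$ that are tight somewhere on $K$ has at most $3rN$ elements. The other inequalities of $P$ are strict on all of $K$, so they can be dropped from its description.

Every face of $K$ of dimension $i$ lies in a face of $P$ of dimension at most $i+1$. For a vertex $\ve z$ of $K$, the smallest face of $P$ containing $\ve z$ is thus a vertex or an edge. Let $\ve z^+$ be a vertex of that face maximizing $\ve c$. Then $\ve z^+\in K$, and $\ve z^+=\ve z$ if $\ve z$ is a vertex of $P$.

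If $\ve z_1,\ve z_2$ are adjacent in $K$, then $\ve z_1^+,\ve z_2^+$ lie in a common face of $P$ of dimension at most two. If the dimension is less than two, they are equal or adjacent. Otherwise the face is a polygon, and its vertices in the halfspace of the cap are consecutive. So $\ve z_1^+$ and $\ve z_2^+$ are joined by edges of the polygon that lie in $K$. Distinct such edges are cut out by distinct inequalities of $I$. Each edge of a path in $K$ can therefore be replaced by at most $3rN$ edges of $P$.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:local}]
Let $\ve x,\ve y$ be vertices of $P$. Sum the outer normals of $d$ linearly independent inequalities tight at $\ve x$, and divide by $d2^L$. This gives a vector $\ve c^{\ve x}$ with $\|\ve c^{\ve x}\|_\infty\le1$ that is maximized only at $\ve x$. By Cramer's rule, the coordinates of each vertex have a common denominator of at most $D:=d!\,2^{dL}$. So every other vertex is worse than $\ve x$ by at least $\gamma:=1/(d2^LD^2)$. Define $\ve c^{\ve y}$ likewise. Let $\Lambda$ be the least integer with $2^\Lambda-1>d/\gamma$, and set
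\[
\theta:=\frac{\rho^4}{10^6\Lambda d^4},\qquad J:=\frac\Lambda\theta,\qquad t_j:=(1+\theta)^j-1.
\]
The numbers $\Lambda$, $1/\theta$ and $J$ are integers bounded by a polynomial in $d,r,L$. Moreover $t_0=0$ and $t_J\ge2^\Lambda-1>d/\gamma$.

Choose $\ve u'$ uniformly in $[0,1]^d$, and consider the $2J$ caps
\[
K(\ve u'+t_j\ve c,\ 4\theta d),\qquad\ve c\in\{\ve c^{\ve x},\ve c^{\ve y}\},\quad0\le j<J.
\]
By Lemma~\ref{lem:thin}, the probability that one of them is not thin is at most $2J\cdot10^4d^2(4\theta d)^2/\rho^4=0.32$. Fix $\ve u'$ for which all are thin, and round its coordinates down to multiples of $\theta$ to obtain $\ve u$. By~\eqref{eq:caps}, the caps $K(\ve u+t_j\ve c,2\theta d)$ are thin as well.

Let $\ve v_0$ be a vertex maximizing $\ve u$. For $\ve c=\ve c^{\ve x}$, put $\ve c_j:=\ve u+t_j\ve c$, and let $\ve v_j$ be a vertex maximizing $\ve c_j$ for $1\le j\le J$. Since $t_J\gamma>d$, we have $\ve v_J=\ve x$. From $t_{j+1}=(1+\theta)t_j+\theta$ we get
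\[
\frac{\ve c_{j+1}}{1+\theta}-\ve c_j=\frac\theta{1+\theta}(\ve c-\ve u),
\]
a vector of $\ell_\infty$-norm at most $2\theta$. By~\eqref{eq:caps}, both $\ve v_j$ and $\ve v_{j+1}$ lie in the thin cap $K(\ve c_j,2\theta d)$.

The inequality $\ve c_j\cdot\ve z\ge\ve c_j\cdot\ve v_j-2\theta d$ of this cap has encoding length polynomial in $d,r,L$. Lemma~\ref{lem:cap} therefore bounds the distance from $\ve v_j$ to $\ve v_{j+1}$ by $3rN\cdot\Delta(d,4rN,L')$, with $L'$ polynomial in $d,r,L$. The same argument with $\ve c=\ve c^{\ve y}$ connects $\ve v_0$ to $\ve y$. The distance between $\ve x$ and $\ve y$ is thus at most $6rJN\cdot\Delta(d,4rN,L')$.\qed
\end{proof}

\section{Proof of Theorem~\ref{thm:equiv}}
\label{sec:equiv}

We saw that the system defining $\mathrm{Sub}(G)$ is $(m,O(n^3))$-sparse. So the first statement implies the second, by Theorem~\ref{thm:local}. The converse follows from the next lemma. Universality statements of this kind are known~\cite{DO06,PW19}, and we claim no novelty for this one. We include a proof because we need an affine isomorphism. It uses the exclusive-or gadget of Garey, Johnson, and Tarjan~\cite{GJT76}.

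\begin{lemma}
Every nonempty polytope defined by a rational system of encoding length $\ell$ is affinely isomorphic to $\mathrm{Sub}(G)$ for a simple graph $G$ with $\ell^{O(1)}$ vertices.
\end{lemma}
\begin{proof}
After a translation and the introduction of slack variables, the polytope has the form $\{\ve y\ge\ve 0:A\ve y=\ve a\}$, with integer data of polynomial size and coordinates at most $2^{\ell^{O(1)}}$. Scale it by $t=2^{-J}$, where $t$ is produced by a halving chain. Each equation then equates two nonnegative integer combinations of $t$ and the scaled variables. By repeated doubling and adding, these can be expressed through polynomially many equations of the forms $\xi+\xi'=\xi''$ and $\xi=1$, in which every new variable is determined by the old ones. For a sufficiently large $J=\ell^{O(1)}$, all variables lie in $[0,1]$ on the solution set.

Call $\xi$ and $1-\xi$ \emph{literals}. We have reduced to a polytope in $[0,1]^X$ given by equations, each stating that a sum of literals equals $1$. By adding the equations $\xi+(1-\xi)=1$, we may assume that every literal occurs.

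Take a cycle of odd length at least three, and replace its edges by bundles of parallel edges. We use a bundle $\{e_\xi,\bar e_\xi\}$ for each variable, a bundle with one edge per literal for each equation, and single edges as padding. As the cycle is odd, a nonnegative vector has degree $2$ at all vertices if and only if every bundle has total value $1$. Such a vector satisfies all cut constraints. To obtain our polytope, it remains to impose \emph{couplings} $x_e+x_f=1$: we couple each edge standing for a literal $\xi$ with $\bar e_\xi$, and each edge standing for $1-\xi$ with $e_\xi$.

For each coupling, subdivide $e$ by four new consecutive vertices $a_1,\dots,a_4$, and $f$ by four new consecutive vertices $b_1,\dots,b_4$. Add vertices $c_1,\dots,c_4$, with $c_i$ adjacent only to $a_i$ and $b_i$. The resulting graph $G$ is simple and has polynomial size.

In a point of $\mathrm{Sub}(G)$, both edges at each $c_i$ have value $1$. Along the path that replaces an edge $e$, the values therefore alternate as $x_e,1-x_e,\dots,x_e$, for some $x_e\in[0,1]$. These numbers determine the point, and they sum to $1$ on each bundle. For a coupling of $e$ and $f$, the subtour constraints on the two sets $\{a_i,b_i,c_i,a_{i+1},b_{i+1},c_{i+1}\}$ with $i=1,2$ read
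\[
4+(1-x_e)+(1-x_f)\le5\qquad\text{and}\qquad4+x_e+x_f\le5.
\]
Hence $x_e+x_f=1$.

Conversely, take values satisfying all bundle equations and couplings, and insert the gadgets one at a time. Each insertion replaces two edges, of values $x_e$ and $x_f=1-x_e$, by the sum of two paths with these weights. The first path keeps the ends of the first edge, and has the inner vertices
\[
a_1,c_1,b_1,b_2,c_2,a_2,a_3,c_3,b_3,b_4,c_4,a_4.
\]
The second is symmetric, with the roles of the $a_i$ and $b_i$ exchanged. This produces the alternating values above, and all degrees are $2$. If a cut separates two old vertices, each path crosses it whenever the edge it replaces did, so its value is still at least $2$. Any other cut is crossed at least twice by both paths, and has value at least $2x_e+2x_f=2$. Thus we obtain a point of $\mathrm{Sub}(G)$, and the two polytopes are affinely isomorphic.\qed
\end{proof}

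\begin{thebibliography}{99}
\bibitem{B26} Black, A.E.: Monotone diameters of lattice polytopes. arXiv:2609.08647 (2026)
\bibitem{BS26} Black, A.E., Steiner, R.: Finding short paths on simple polytopes. arXiv:2603.05482 (2026)
\bibitem{BR13} Brunsch, T., R\"oglin, H.: Finding short paths on polytopes by the shadow vertex algorithm. In: Proc. ICALP (2013)
\bibitem{CDEHW20} Cardinal, J., Demaine, E.D., Eppstein, D., Hearn, R.A., Winslow, A.: Reconfiguration of satisfying assignments and subset sums: easy to find, hard to connect. Theor. Comput. Sci. \textbf{806} (2020)
\bibitem{CS23} Cardinal, J., Steiner, R.: Shortest paths on polymatroids and hypergraphic polytopes. arXiv:2311.00779 (2023)
\bibitem{C83} Carstensen, P.J.: Complexity of some parametric integer and network programming problems. Math. Program. \textbf{26} (1983)
\bibitem{DO06} De Loera, J.A., Onn, S.: All linear and integer programs are slim 3-way transportation programs. SIAM J. Optim. \textbf{17} (2006)
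\bibitem{D26} Dorfer, J.: Flip distance between triangulations of convex polygons is NP-complete. arXiv:2602.22874 (2026)
\bibitem{E70} Edmonds, J.: Submodular functions, matroids, and certain polyhedra. In: Combinatorial Structures and Their Applications. Gordon and Breach (1970)
\bibitem{FS15} Fearnley, J., Savani, R.: The complexity of the simplex method. In: Proc. STOC (2015)
\bibitem{GJT76} Garey, M.R., Johnson, D.S., Tarjan, R.E.: The planar Hamiltonian circuit problem is NP-complete. SIAM J. Comput. \textbf{5} (1976)
\bibitem{G06} Goemans, M.X.: Minimum bounded degree spanning trees. In: Proc. FOCS (2006)
\bibitem{GLS88} Gr\"otschel, M., Lov\'asz, L., Schrijver, A.: Geometric Algorithms and Combinatorial Optimization. Springer (1988)
\bibitem{HK70} Held, M., Karp, R.M.: The traveling-salesman problem and minimum spanning trees. Oper. Res. \textbf{18} (1970)
\bibitem{I23} Ito, T., Kakimura, N., Kamiyama, N., Kobayashi, Y., Maezawa, S., Nozaki, Y., Okamoto, Y.: Hardness of finding combinatorial shortest paths on graph associahedra. In: Proc. ICALP (2023)
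\bibitem{KK92} Kalai, G., Kleitman, D.J.: A quasi-polynomial bound for the diameter of graphs of polyhedra. Bull. Amer. Math. Soc. \textbf{26} (1992)
\bibitem{KS96} Karger, D.R., Stein, C.: A new approach to the minimum cut problem. J. ACM \textbf{43} (1996)
\bibitem{M99} Mulmuley, K.: Lower bounds in a parallel model without bit operations. SIAM J. Comput. \textbf{28} (1999)
\bibitem{MVV87} Mulmuley, K., Vazirani, U.V., Vazirani, V.V.: Matching is as easy as matrix inversion. Combinatorica \textbf{7} (1987)
\bibitem{N89} Naddef, D.: The Hirsch conjecture is true for $(0,1)$-polytopes. Math. Program. \textbf{45} (1989)
\bibitem{PW19} Pr\r{u}\v{s}a, D., Werner, T.: Solving LP relaxations of some NP-hard problems is as hard as solving any linear program. SIAM J. Optim. \textbf{29} (2019)
\bibitem{S12} Santos, F.: A counterexample to the Hirsch conjecture. Ann. of Math. \textbf{176} (2012)
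\bibitem{SL15} Singh, M., Lau, L.C.: Approximating minimum bounded degree spanning trees to within one of optimal. J. ACM \textbf{62} (2015)
\end{thebibliography}

\end{document}
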